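\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\G}{\mathcal G}
\newcommand{\sV}{\mathscr V}
\newcommand{\sL}{\mathscr L}
\newcommand{\sF}{\mathscr F}
\newcommand{\bx}{\mathbf x}
\newcommand{\ltop}{\lambda_{\mathrm{top}}}
\DeclareMathOperator{\dist}{dist}
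\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Law}{Law}

\title{Weak synchronisation and the topology of the state space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that for SDEs on $\R^d$ a negative top Lyapunov exponent implies synchronisation by noise, with no hypothesis on the two-point motion. The one-point motion is assumed to be hypoelliptic and mixing with full support. The noise may be multiplicative, and for analytic coefficients the parabolic H\"ormander condition is enough.

The result follows from a structure theorem on simply connected manifolds. A locally stable stochastic flow decomposes into a tower of fibre bundles, and the number of its random sinks is the product of the orders of finite symmetry groups acting freely on the fibres. On a closed simply connected manifold this number therefore divides the Euler characteristic. In the context of sampling, it is also shown that every elliptic sampler on $\R^d$ or on a closed manifold has a synchronising noise frame.
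\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

An SDE synchronises if solutions driven by one and the same noise forget where they started. A negative top Lyapunov exponent $\ltop$ settles the local part of this problem. By a theorem of Le Jan \cite{LJ87}, the dynamics then concentrates on finitely many random sinks,
\[
A(\omega)=\{a_1(\omega),\dots,a_N(\omega)\},
\]
and weak synchronisation is the statement that $N=1$.

The general criteria for passing from $N<\infty$ to $N=1$ all make an assumption on the two-point motion. Baxendale \cite{Bax91} assumes that any two points can be brought closer together. Flandoli, Gess and Scheutzow \cite{FGS17} use transitivity properties, which they verify for non-degenerate additive noise, leaving multiplicative and degenerate noise open. Gess, Gvalani and Hu \cite{GGH26} treat multiplicative noise under a H\"ormander condition for the two-point motion off the diagonal of $\R^{2d}$. They also show that some assumption is needed in general: a natural elliptic sampler on the circle has $\ltop<0$ and fails to synchronise, because it commutes with the half-turn \cite[Proposition 3.18]{GGH26}.

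The purpose of this paper is to show that on simply connected spaces finite symmetries are the only obstruction, and that $\R^d$ has no room for them.

\paragraph{SDEs on $\R^d$.}
Consider
\begin{equation}\label{eq:ito}
\dd X_t=b(X_t)\,\dd t+\sigma(X_t)\,\dd W_t
\end{equation}
with smooth coefficients whose first and second derivatives are bounded. Suppose that the equation has an invariant probability measure and that the columns of $\sigma$ satisfy H\"ormander's condition on $\R^d$, for instance that $\sigma\sigma^T>0$. Theorem \ref{thm:Rd} states that
\[
\ltop<0\quad\Longrightarrow\quad\text{weak synchronisation},
\]
and that any two trajectories then converge almost surely at an exponential rate. For analytic coefficients the same holds under the parabolic H\"ormander condition, provided the equation is mixing with full support. This includes kinetic Langevin dynamics.

\paragraph{The number of sinks.}
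Theorem \ref{thm:structure} computes $N$ on every simply connected manifold $M$. The SDE descends along a tower of fibre bundles
\[
M=M_0\longrightarrow M_1\longrightarrow\dots\longrightarrow M_r=\{\mathrm{pt}\},
\qquad\text{and}\qquad N=|Z_1|\cdots|Z_r| .
\]
Here $Z_i$ is the finite group of symmetries of the equation on $M_{i-1}$ that preserve the fibres over $M_i$. These groups act freely. Hence $N=1$ if $M$ is contractible, and
\[
N\ \text{divides}\ \chi(M)
\]
if $M$ is closed. For example, a locally stable elliptic flow has one or two sinks on an even-dimensional sphere, whereas every number occurs on an odd-dimensional one.

\paragraph{Method.}
The future of the noise colours a dense open subset of $M$ with $N$ colours, the basins of the sinks. The past of the noise supplies $N$-tuples of points that can never be brought together, and each such tuple receives all $N$ colours. If a tuple is deformed so that one of its points crosses a basin boundary, a second point must therefore cross at the same moment. This rigidity forces an invariant foliation or a symmetry to exist locally. Simple connectivity makes these objects global, and local stability shows that the leaves of the foliation are the fibres of a bundle. The theorem then follows by induction on the dimension.

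\subsection{Relevance to sampling}

Richardson--Romberg extrapolation runs two discretisations of a sampler with a common noise. It removes the leading bias at no cost in asymptotic variance when the two-point motion converges to the diagonal coupling \cite{LPP15}, and weak synchronisation guarantees this convergence. On $\R^d$, our results reduce the question to the sign of $\ltop$.

Gess, Gvalani and Hu stress that the generator of a sampler does not determine its noise frame $\sigma$. They ask whether a synchronising frame can be chosen for a given diffusion matrix, and they find one in a one-dimensional example \cite[Section 3.3]{GGH26}. Theorem \ref{thm:frames} gives a positive answer for elliptic samplers on $\R^d$ and on all closed manifolds, with $\ltop$ as negative as desired.

\subsection{Overview of the existing literature}

\paragraph{Literature on synchronisation by noise.}
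Besides \cite{Bax91,FGS17,GGH26}, the closest results are those of Newman \cite{New18,New15}, who characterises synchronisation of locally stable systems by properties of the two-point motion. Weak synchronisation is also characterised in terms of the two-point motion in \cite{CGS16}. Particular equations with degenerate noise are analysed in \cite{Vor16,LS25}. On the circle, the alternative between synchronisation, an isometric structure and a finite symmetry goes back to Antonov \cite{Ant84}; see also \cite{DKN07,Mal17}. Those arguments use the cyclic order. Theorem \ref{thm:structure} can be seen as a counterpart in higher dimensions.

\paragraph{Sources of the ideas used here.}
The picture of finitely many sinks with open basins in Lemma \ref{lem:clusters} is due to Le Jan \cite{LJ87}; see also \cite{New15}. The relation ``these two points synchronise almost surely'' is the analogue of the stability congruence for finite automata \cite{CKK02}, and tuples that cannot be merged play a similar role in the road colouring problem. The commuting transverse vector field in Lemma \ref{lem:foliation} is taken from Molino's theory of leaf closures \cite{Mol88}. The topological step for $\R^d$ is the argument of Borel and Serre \cite{BS50}. Stabilisation by linear noise, which underlies Theorem \ref{thm:frames}, is classical; see for example \cite{ACW83}.

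\subsection{Organisation of the paper}

Section \ref{sec:prelim} contains the assumptions and the standard facts we use. In Section \ref{sec:main} we first study sinks at the level of the random dynamical system, and then state and prove the main results. Section \ref{sec:appl} treats noise frames and McKean--Vlasov equations.

\section{Preliminaries}\label{sec:prelim}

Let $M$ be a connected smooth manifold without boundary, and let $\dist\le1$ be a metric inducing its topology. Given smooth vector fields $V_0,\dots,V_m$, consider
\begin{equation}\label{eq:sde}
\dd X_t=V_0(X_t)\,\dd t+\sum_{k=1}^mV_k(X_t)\circ\dd W^k_t
\end{equation}
over the two-sided Wiener space $(\Omega,\PP,(\theta_t)_{t\in\R})$. We say that \eqref{eq:sde} \emph{generates a flow} if its solutions have a version $\varphi_t(\omega,x)$, $t\ge0$, such that $\varphi_t(\omega,x)$ and $D\varphi_t(\omega,x)$ are continuous in $(t,x)$ and $D\varphi_t$ is invertible. The cocycle identity $\varphi_{s+t}(\omega,\cdot)=\varphi_t(\theta_s\omega,\varphi_s(\omega,\cdot))$ then holds almost surely for each $s$.

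We write $P_t$ for the transition semigroup. It is \emph{strongly mixing} with respect to an invariant probability measure $\mu$ if $P_t(x,\cdot)\to\mu$ weakly for every $x$. Maps and vector fields on $M$ act diagonally on $M^k$. The flow acting on $M^k$ is the \emph{$k$-point motion}.

\begin{definition}[Weak synchronisation]
\emph{Weak synchronisation} occurs if there is a random point $a(\omega)$ such that $\varphi_t(\omega,a(\omega))=a(\theta_t\omega)$ almost surely for each $t$, and $\varphi_t(\theta_{-t}\omega,x)\to a(\omega)$ in probability for each $x\in M$.
\end{definition}

\begin{definition}[Collapse]
A set $S\subset M$ \emph{collapses} for $\omega$ if
\[
\lim_{T\to\infty}\frac1T\int_0^T\diam\varphi_t(\omega,S)\,\dd t=0 .
\]
We write $x\sim_\omega y$ if $\{x,y\}$ collapses. This is an equivalence relation. The union of all collapsing open sets is denoted by $O(\omega)$. Each equivalence class meets $O(\omega)$ in an open set.
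\end{definition}

We use time averages because this form of stability passes to quotients of non-compact spaces.

\begin{assumption}[Stable system]\label{ass}
\leavevmode
\begin{enumerate}[(i)]
\item One of the following holds.
\begin{itemize}
\item[(H)] $V_1,\dots,V_m$ are complete, and together with their iterated brackets they span $T_xM$ for every $x$.
\item[(H$'$)] $M$ and $V_0,\dots,V_m$ are real-analytic, all these fields are complete, and the parabolic H\"ormander condition holds: the ideal generated by $V_1,\dots,V_m$ in $\mathrm{Lie}(V_0,\dots,V_m)$ spans $T_xM$ for every $x$.
\end{itemize}
\item Equation \eqref{eq:sde} generates a flow and is strongly mixing with respect to a probability measure $\mu$ of full support.
\item Some non-empty open set collapses with positive probability.
\end{enumerate}
\end{assumption}

An equation satisfying Assumption \ref{ass} is called a \emph{stable system}. A one-point space counts as a stable system. Under (H), mixing and full support follow from the mere existence of an invariant probability measure. Indeed, $P_t$ is then strong Feller and irreducible, so Doob's theorem applies \cite[Section 4.2]{DZ96}.

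We shall use the following standard consequences of (i) and (ii).

\begin{enumerate}[(F1)]
\item By H\"ormander's theorem, $x\mapsto P_1(x,\cdot)$ is continuous in total variation. Hence $P_t(x,\cdot)\to\mu$ in total variation for every $x$. In particular, bounded harmonic functions are constant. Moreover, for every $x$ and every Borel set $K$, the fraction of time that $\varphi_t(x)$ spends in $K$ tends to $\mu(K)$ almost surely.

\item The \emph{statistical equilibrium} $\mu_\omega=\lim_{t\to\infty}\varphi_t(\theta_{-t}\omega,\cdot)_*\mu$ exists as an almost sure weak limit along any sequence of times. It does not depend on the sequence and satisfies $\varphi_t(\omega,\cdot)_*\mu_\omega=\mu_{\theta_t\omega}$. Thus the law of the $k$-point motion started from $\mu^{\otimes k}$ converges weakly to the invariant measure $\nu_k=\EE\,\mu_\omega^{\otimes k}$. Either $\mu_\omega$ has almost surely no atoms, or it is almost surely uniform on a deterministic finite number of points; see \cite{LJ87} and \cite[Lemma 2.19]{FGS17}.

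\item A \emph{control path} is a solution of $\dot x=V_0+\sum_ku_kV_k$ with piecewise constant $u$. By the support theorem \cite{SV72}, a closed subset of $M^k$ that the $k$-point motion almost surely never leaves is forward invariant under control paths. Taking $u=0$ and letting $|u|\to\infty$, we see that such a set is invariant under the forward flow of $V_0$ and under the full flows of $V_1,\dots,V_m$.

\item Any point $x$ can be joined to any point $x'$ by a control path. Indeed, by Krener's accessibility theorem for the reversed system \cite[Chapter 3]{Jur97}, the points from which $x'$ can be reached contain a non-empty open set. This set can be reached from $x$ by (ii) and the support theorem.
\end{enumerate}

By the \emph{standard setting} we mean that either $M$ is closed, or $M=\R^d$ and the It\^o coefficients $b,\sigma$ are smooth with bounded first and second derivatives. In this setting $V_0,\dots,V_m$ are complete and \eqref{eq:sde} generates a flow \cite{Kun90}. Under (ii), the exponent $\ltop=\lim_n\frac1n\log\|D\varphi_n(\omega,x)\|$ exists and is constant $\PP\otimes\mu$-almost everywhere.

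If $\ltop<0$, the local stable manifold theorem applies; see \cite{Rue79}, \cite[Lemma 3.1]{FGS17} and \cite[Lemma 3.9]{GGH26}. For each $\gamma\in(0,-\ltop)$ it gives measurable functions $\alpha,\beta>0$ of $x$ and of the future noise such that, for $\PP\otimes\mu$-almost every $(\omega,x)$,
\begin{equation}\label{eq:smt}
d(\varphi_n(\omega,x),\varphi_n(\omega,y))\le\beta(\omega,x)\,\e^{-\gamma n}
\quad\text{for all }n\in\mathbb N\text{ and }d(x,y)<\alpha(\omega,x).
\end{equation}
Here $d$ is the Riemannian distance, and we take $\dist=d\wedge1$.

\begin{lemma}\label{lem:lyap}
In the standard setting, Assumption \ref{ass}(ii) and $\ltop<0$ imply Assumption \ref{ass}(iii).
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, choose $\delta>0$ such that the set of $(\omega,x)$ with $\sup_{s\le1}\diam\varphi_s(\omega,B(x,\delta))\le\varepsilon$ has measure at least $1-\varepsilon$. By the ergodic theorem, $(\theta_n\omega,\varphi_n(\omega,x))$ lies in this set for all $n$ outside a set of density at most $\varepsilon$. Together with \eqref{eq:smt}, this shows that $B(x,\alpha(\omega,x))$ collapses for almost every $(\omega,x)$. Hence some element of a countable basis of the topology collapses with positive probability.
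\end{proof}

Finally, we introduce a group. Put $I=\{1,\dots,m\}$ under (H) and $I=\{0,\dots,m\}$ under (H$'$). Let $\G$ be the group of diffeomorphisms generated by the flows $\e^{tV_k}$, $k\in I$, $t\in\R$, and let
\[
\sV=\{g_*V_k:\ g\in\G,\ 0\le k\le m\},\qquad \sV_c=\{g_*V_k:\ g\in\G,\ k\in I\}.
\]
The fields in $\sV_c$ are complete, and their flows belong to $\G$. Brackets are limits of linear combinations of such fields, so $\sV_c$ spans every tangent space. Therefore $\G$ has open orbits, and so it acts transitively on $M$.

\section{Weak synchronisation for multiplicative SDEs}\label{sec:main}

\subsection{Sinks at the level of the random dynamical system}

Throughout this subsection, \eqref{eq:sde} is a stable system. We set
\[
p(x,y)=\PP(x\sim_\omega y).
\]

\begin{lemma}[Sinks and basins]\label{lem:clusters}
\leavevmode
\begin{enumerate}[(i)]
\item Each fixed $x\in M$ lies in $O(\omega)$ almost surely.
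\item The measure $\mu_\omega$ is almost surely uniform on $N=N(M)<\infty$ points, which we call the \emph{sinks}.
\item The function $p$ is continuous. The closed sets $\{p=0\}$ and $\{p=1\}$ have the invariance properties listed in \textup{(F3)}.
\item Almost surely, $p$ vanishes on every pair of distinct sinks.
\item Weak synchronisation occurs if and only if $N=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $\varphi_t(\omega,\cdot)$ is continuous and open, so $x\in O(\omega)$ if and only if $\varphi_t(\omega,x)\in O(\theta_t\omega)$. Hence $x\mapsto\PP(x\in O)$ is harmonic, and it is constant by (F1). The constant is positive by Assumption \ref{ass}(iii). It equals $\PP(x\in O\mid W_s,\,0\le s\le t)$ for every $t$, so it is $1$ by L\'evy's zero--one law.

(ii) Since $\mu$ has full support, $c=\int p\,\dd\mu^{\otimes2}$ is positive. Start the two-point motion from $\mu^{\otimes2}$ and average in time. By (F2) and the portmanteau theorem, $\nu_2(\dist\le\varepsilon)\ge c$ for every $\varepsilon>0$. Thus $\nu_2$ charges the diagonal, $\mu_\omega$ has atoms, and (F2) applies.

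(iii) Let $(x_j,y_j)\to(x,y)$. By (i), almost surely $x_j\sim x$ and $y_j\sim y$ for all large $j$. So $p$ is continuous by dominated convergence. The process $p(\varphi_tx,\varphi_ty)$ is a martingale with values in $[0,1]$, and it is therefore constant if it starts at $0$ or at $1$.

(iv) Start the two-point motion from $\nu_2$, so that it is stationary. The time average of $\dist$ converges to the conditional expectation of its initial value given the invariant $\sigma$-algebra. This limit is almost surely positive on the event that the initial value is positive. Hence $p=0$ at $\nu_2$-almost every point off the diagonal.

(v) Weak synchronisation forces $\nu_2$ to live on the diagonal, so $N=1$. Conversely, let $\mu_\omega=\delta_{a(\omega)}$. Then $a$ is invariant by (F2), and
\[
\EE\dist\big(\varphi_{2s}(\theta_{-2s}\omega,x),a(\omega)\big)\le\|P_s(x,\cdot)-\mu\|_{\mathrm{TV}}+\EE\int\dist\big(\varphi_s(\theta_{-s}\omega,y),a(\omega)\big)\,\mu(\dd y).
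\]
Both terms tend to $0$.
\end{proof}

\begin{definition}[Factors and symmetries]
A \emph{factor} is an equation on a manifold $M'$, with vector fields $V_k'$ and flow $\varphi'$, together with a surjective submersion $\pi:M\to M'$ such that $D\pi\,V_k=V_k'\circ\pi$ for all $k$ and $\pi\circ\varphi_t=\varphi'_t\circ\pi$. Under (H$'$), all these data are required to be analytic. A \emph{symmetry} is a diffeomorphism of $M$ that preserves each of $V_0,\dots,V_m$.
\end{definition}

\begin{lemma}[Factors]\label{lem:factor}
A factor $\pi:M\to M'$ of a stable system is a stable system. Above each of its sinks lie exactly $n=N(M)/N(M')$ sinks of $M$. Any $n+1$ fixed points of one fibre almost surely contain a pair related by $\sim_\omega$.
\end{lemma}

\begin{proof}
Parts (i) and (ii) of Assumption \ref{ass} pass to $M'$, with invariant measure $\pi_*\mu$. For (iii), let $U$ be an open set that collapses with positive probability, and fix $x\in U$. Given $\varepsilon>0$, take a compact set $K$ with $\mu(K)>1-\varepsilon$. There is $\delta>0$ such that $\diam\pi(S)<\varepsilon$ whenever $S$ meets $K$ and $\diam S<\delta$. By (F1), $\varphi_t(x)\in K$ for a fraction $\mu(K)$ of all times. Hence, almost surely, the open set $\pi(U)$ collapses whenever $U$ does.

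The statistical equilibrium of the factor is $\pi_*\mu_\omega$. Both equilibria are uniform, which gives the second claim.

For the last claim, define on $M^{n+1}$
\[
q(x_0,\dots,x_n)=\PP\big(x_i\not\sim x_j\ \text{and}\ \pi x_i\sim\pi x_j\ \text{for all }i\ne j\big).
\]
Like $p$, this function is continuous and harmonic. So $\int q\,\dd\mu^{\otimes(n+1)}=\int q\,\dd\nu_{n+1}$ by (F2). Among any $n+1$ sinks, either two coincide or two project to distinct sinks of $M'$. By Lemma \ref{lem:clusters}(iv) for $M'$, we get $q=0$ $\nu_{n+1}$-almost everywhere. Since $q$ is continuous and $\mu$ has full support, $q$ vanishes identically. For points in one fibre the conditions $\pi x_i\sim\pi x_j$ hold trivially, and the claim follows.
\end{proof}

\begin{lemma}[Symmetries]\label{lem:sym}
Every group $Z$ of symmetries of a stable system is finite and acts freely. The quotient $M/Z$ is a factor, and $N(M)=|Z|\,N(M/Z)$.
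\end{lemma}

\begin{proof}
A symmetry commutes with the transitive group $\G$. So it is the identity as soon as it has a fixed point, and under (H$'$) it is analytic. It also commutes almost surely with the flow. It therefore preserves $\mu$, which is the only invariant probability measure, and almost surely it preserves $\mu_\omega$. Thus each element of $Z$ permutes the sinks. If $Z$ had $N+1$ distinct elements, they would map one sink to $N+1$ distinct sinks. So $Z$ is finite, and the sinks form $N(M)/|Z|$ free orbits.
\end{proof}

\subsection{Main results}

\begin{theorem}[Structure theorem]\label{thm:structure}
Consider a stable system on a simply connected manifold $M$. There is a sequence of factors
\[
M=M_0\xrightarrow{\ \pi_1\ }M_1\xrightarrow{\ \pi_2\ }\cdots\xrightarrow{\ \pi_r\ }M_r=\{\mathrm{pt}\}
\]
with the following properties. Each $M_i$ is simply connected, and each $\pi_i$ is a locally trivial fibre bundle with connected fibre $F_i$. The group $Z_i$ of those symmetries of $M_{i-1}$ that preserve every fibre of $\pi_i$ is finite and acts freely, and
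\[
N(M)=|Z_1|\cdots|Z_r| .
\]
In particular, weak synchronisation fails if and only if some factor has a symmetry other than the identity.
\end{theorem}

\begin{corollary}\label{cor:top}
Consider a stable system on $M$.
\begin{enumerate}[(i)]
\item If $M$ is contractible, then weak synchronisation occurs.
\item If $M$ is closed and simply connected, then $N(M)$ divides the Euler characteristic $\chi(M)$. Under \textup{(H)}, the same holds for every closed manifold with finite fundamental group.
\end{enumerate}
\end{corollary}

\begin{theorem}\label{thm:Rd}
Let the coefficients of \eqref{eq:ito} be smooth on $\R^d$, with bounded first and second derivatives. Assume one of the following.
\begin{enumerate}[(a)]
\item The columns of $\sigma$ and their iterated brackets span $\R^d$ at every point, and there is an invariant probability measure $\mu$.
\item The coefficients are real-analytic, the parabolic H\"ormander condition holds, and the equation is strongly mixing with respect to a probability measure $\mu$ of full support.
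\end{enumerate}
If $\ltop<0$, then weak synchronisation occurs. Moreover, for all $x,y\in\R^d$, the law of $(\varphi_t(x),\varphi_t(y))$ converges weakly to the diagonal coupling of $\mu$, and almost surely
\begin{equation}\label{eq:rate}
\limsup_{n\to\infty}\frac1n\log|\varphi_n(x)-\varphi_n(y)|\le\ltop .
\end{equation}
\end{theorem}

\begin{remark}
H\"ormander's condition for the two-point motion implies the one-point condition in (a). So Theorem \ref{thm:Rd} contains case (ii) of \cite[Theorem 3.5]{GGH26}. Case (b) applies to kinetic Langevin dynamics with an analytic potential $U$, if $\e^{-U}$ is integrable and $U$ has bounded second and third derivatives. Under (H) the drift need not be complete, so Corollary \ref{cor:top}(i) also allows drifts of superlinear growth, such as that of a double-well potential.
\end{remark}

In the next three subsections, \eqref{eq:sde} is a stable system and $M$ is simply connected.

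\subsection{Extension of invariant germs}

We work with three bundles $E\to M$:
\begin{itemize}
\item a Grassmann bundle of $TM$;
\item the product $M\times M$, with the first projection;
\item the normal bundle $TM/\sL$ of a foliation $\sL$ that is preserved by the local flows of all fields in $\sV$.
\end{itemize}
A foliation with this property is called \emph{invariant}. We identify foliations with their tangent distributions.

In each case $\G$ acts on $E$, and every $\xi\in\sV$ has a natural lift to $E$. A smooth section over an open subset of $M$ is called \emph{invariant} if the lifts of all $\xi\in\sV$ are tangent to its graph. The group $\G$ maps invariant local sections to invariant local sections.

A global invariant section is preserved by $\G$. Its graph is a closed submanifold to which the lifts of $V_0,\dots,V_m$ are tangent, so the section is also preserved by the stochastic flow. By continuity, this holds almost surely at all times and all points simultaneously.

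\begin{lemma}\label{lem:ext}
Every germ of an invariant local section extends to a global invariant section.
\end{lemma}

\begin{proof}
Let $\widetilde M\subset E$ be the union of the graphs of all invariant local sections. Fix $x\in M$, and choose $\xi_1,\dots,\xi_d\in\sV_c$ that form a basis at $x$. Put $g_t=\e^{t_1\xi_1}\cdots\e^{t_d\xi_d}$. Let $D$ be a ball about $0$ that is mapped diffeomorphically by $t\mapsto g_tx$ onto a neighbourhood $U$ of $x$.

An invariant graph through a point $v\in E_x$ contains $g_tv$ for all small $t$, so it is determined by $v$ near $x$. Hence the invariant graphs form a basis of a topology on $\widetilde M$, for which $\widetilde M\to M$ is a local homeomorphism.

For $v\in\widetilde M\cap E_x$, define a section over $U$ by $s_v(g_tx)=g_tv$. Let $t^0\in D$. The point $g_{t^0}v$ lies on an invariant graph. For $t$ near $t^0$, the map $g_tg_{t^0}^{-1}$ is a composition of short-time flows of $d$ fixed elements of $\sV_c$, so $g_tv$ lies on the same graph. Thus $s_v$ is invariant.

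The graphs of the sections $s_v$ are disjoint and exhaust the part of $\widetilde M$ above $U$, as one sees by applying $g_t^{-1}$. So $\widetilde M\to M$ is a covering map. Since $M$ is simply connected, each component of $\widetilde M$ is the graph of a global section.
\end{proof}

We record two consequences of the lemma and of the transitivity of $\G$.
\begin{enumerate}[(E1)]
\item An invariant involutive distribution defined near a point extends, as a germ, to an invariant foliation of $M$. Indeed, the extension is involutive on an open set and is preserved by $\G$.
\item A germ of a diffeomorphism between open subsets of $M$ that preserves every $\xi\in\sV$ extends to a symmetry. To see this, extend both the germ and its inverse. Their compositions commute with $\G$ and fix a point, so they are the identity.
\end{enumerate}

\subsection{Invariant foliations are fibrations}

\begin{lemma}\label{lem:foliation}
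Let $\sL$ be an invariant foliation of positive dimension. Its leaf space $M'$ is a simply connected manifold, and the projection $\pi:M\to M'$ is a locally trivial fibre bundle and a factor.
\end{lemma}

\begin{proof}
Let $q$ be the codimension. If $q=0$, then $M'$ is a point, so assume $q\ge1$. Fix $x\in M$ and let $\Lambda$ be its leaf. Take a foliation box $U\ni x$ with a submersion $\tau:U\to\R^q$ whose level sets are the plaques, normalised by $\tau(x)=0$.

Every $\xi\in\sV$ preserves $\sL$. It therefore projects to a vector field $\bar\xi$ in each box, and holonomy maps carry $\bar\xi$ to $\bar\xi$. Choose $\xi_1,\dots,\xi_q\in\sV_c$ such that the vectors $\bar\xi_i(0)$ form a basis, and put
\[
g_t=\e^{t_1\xi_1}\cdots\e^{t_q\xi_q},\qquad \bar g_t=\e^{t_1\bar\xi_1}\cdots\e^{t_q\bar\xi_q}.
\]
Let $D$ be a small ball about $0\in\R^q$. Then $\tau\circ g_t=\bar g_t\circ\tau$ near $x$ for $t\in D$, and $t\mapsto\bar g_t(0)$ is a diffeomorphism of $D$ onto its image.

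\medskip\noindent\textbf{Step (i): $0$ is an isolated point of $\tau(\Lambda\cap U)$.}
Suppose not. Then there are points $x_j\in\Lambda$ with $x_j\to x$ and $u_j=\tau(x_j)\ne0$. We may assume that $u_j/|u_j|\to v$. Define maps $\gamma_j$ near $0\in\R^q$ by
\[
\gamma_j(\bar g_t(0))=\bar g_t(u_j),\qquad t\in D .
\]
Let $c$ be a path in $\Lambda$ from $x$ to $x_j$. The paths $g_t\circ c$ lie in leaves, join $g_tx$ to $g_tx_j$, and depend continuously on $t$. So, near each point of its domain, $\gamma_j$ is the holonomy map along one of these paths. Consequently
\begin{equation}\label{eq:hol}
\bar\xi\circ\gamma_j=D\gamma_j\,\bar\xi\qquad\text{for all }\xi\in\sV .
\end{equation}

The maps $(\gamma_j-\mathrm{id})/|u_j|$ converge locally in $C^1$ to the vector field $R$ given by $R(\bar g_t(0))=D\bar g_t(0)v$. Subtract $\bar\xi$ from both sides of \eqref{eq:hol}, divide by $|u_j|$ and pass to the limit. This gives $[R,\bar\xi]=0$. Thus $R\circ\tau$ is an invariant local section of $TM/\sL$ that does not vanish at $x$. By Lemma \ref{lem:ext} it extends to a global invariant section, which we again denote by $R$.

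Choose a linear form $\ell$ on $\R^q$ and a neighbourhood $U'$ of $x$, relatively compact in $U$, such that $\ell(D\tau\,R)\ge1$ on $U'$. By Lemma \ref{lem:clusters}(i), almost surely $x$ has a collapsing neighbourhood. It contains a path $\eta:[0,\varepsilon]\to M$ with $\eta(0)=x$ and $\dot\eta=R(\eta)$ modulo $\sL$. The flow preserves $\sL$ and $R$, so each path $\varphi_t\circ\eta$ satisfies the same equation.

By (F1) and the collapse, $\varphi_t\circ\eta$ is contained in $U'$ for a set of times of positive lower density. At each of these times, the values of $\ell\circ\tau$ at its two endpoints differ by at least $\varepsilon$. Since $\ell\circ\tau$ is uniformly continuous on $U'$, this contradicts the collapse.

\medskip\noindent\textbf{Step (ii): local product structure.}
If $g_t\Lambda=g_s\Lambda$, then $g_s^{-1}g_tx\in\Lambda$. After shrinking $D$, Step (i) gives $\tau(g_s^{-1}g_tx)=0$. This says that $\bar g_t(0)=\bar g_s(0)$, so $t=s$. Hence
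\[
\Psi:D\times\Lambda\to M,\qquad\Psi(t,y)=g_ty,
\]
is injective, and its slices are distinct leaves.

For fixed $t$, the derivatives $\partial_{t_i}\Psi(t,y)$ are the values at $g_ty$ of $q$ fields from $\sV_c$. These fields are linearly independent modulo $\sL$ at $g_tx$. Their projections are constant along plaques, so they are independent along the whole leaf $g_t\Lambda$. Thus $\Psi$ is a diffeomorphism onto an open union of leaves. These maps provide charts for $M'$ and local trivialisations of $\pi$.

The space $M'$ is Hausdorff. Suppose that a sequence $y_j$ in $M'$ converges both to $y=\pi(x)$ and to $y'$. Write $y_j=g_{t_j}y$ with $t_j\to0$. Then the constant sequence $y=g_{t_j}^{-1}y_j$ converges to $y'$. Points of a locally Euclidean space are closed, so $y=y'$.

\medskip\noindent\textbf{Step (iii): the quotient equation.}
The fields $V_k$ and the flow $\varphi$ preserve $\sL$, so they descend to $M'$. Under (H$'$) the distribution $\sL$ is analytic, because it is transported from one point by analytic flows. So the charts above are analytic too. Finally, $M'$ is simply connected, because $M$ is simply connected and the fibres are connected.
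\end{proof}

\subsection{Counting the sinks in a minimal fibre}

Let $\dim M\ge1$. Choose an invariant foliation $\sF$ of the smallest positive dimension; possibly $\sF=TM$. Let $\pi:M\to M'$ be the factor given by Lemma \ref{lem:foliation}, and let $Z$ be the group of symmetries $f$ with $\pi\circ f=\pi$.

\begin{proposition}\label{prop:step}
We have $N(M)=|Z|\,N(M')$.
\end{proposition}

\begin{proof}
Put $\bar M=M/Z$. By Lemma \ref{lem:sym}, $N(M)=|Z|\,N(\bar M)$. Moreover $M'$ is a factor of $\bar M$. We suppose that $n=N(\bar M)/N(M')\ge2$ and derive a contradiction.

For $x,y\in M$, write $x\approx y$ if their images in $\bar M$ are related by $\sim_\omega$, and let $\bar p(x,y)=\PP(x\approx y)$. Define
\[
\mathcal C=\big\{\bx\in M^n:\ \pi x_1=\dots=\pi x_n,\quad\bar p(x_i,x_j)=0\ \text{for all }i\ne j\big\}.
\]
By Lemmas \ref{lem:clusters} and \ref{lem:factor} applied to $\bar M$, this set is non-empty. It is invariant under the forward flow of $V_0$ and under the full flows of $V_1,\dots,V_m$.

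\medskip\noindent\textbf{Step (i): a manifold of tuples that never merge.}
Among all non-empty embedded submanifolds of $M^n$ contained in $\mathcal C$, choose one of maximal dimension and call it $\Sigma$. We claim that every $\xi\in\sV$ is tangent to $\Sigma$.

Any vector field whose forward flow preserves $\mathcal C$ is tangent to $\Sigma$. Otherwise, flowing a small piece of $\Sigma$ for short positive times would produce a submanifold of higher dimension in $\mathcal C$. Under (H), the group $\G$ preserves $\mathcal C$, so this applies to every $\xi\in\sV$.

Under (H$'$), it applies to $V_0,\dots,V_m$, and then all their brackets are tangent to $\Sigma$ as well. By the theorem of Nagano and Sussmann \cite{Nag66,Sus73}, the tangent space to an orbit of analytic vector fields is spanned by the fields and their iterated brackets. Each $\xi\in\sV$ is tangent to the $\G$-orbits in $M^n$, and the claim follows.

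Since $\sV$ spans $TM$, the coordinate projections $\pr_i:\Sigma\to M$ are submersions. Put $K_i=\ker D\pr_i\subset T\Sigma$. For $i\ne j$, let $L_{ij}$ be the distribution spanned by the sections of $K_i$ and $K_j$ and their iterated brackets. Its rank is lower semicontinuous. Replacing $\Sigma$ by an open subset, we may therefore assume that every $L_{ij}$ has constant rank, and then it is involutive. The local flows of the fields in $\sV$ preserve each $K_i$, and hence each $L_{ij}$.

The map $\rho=\pi\circ\pr_i:\Sigma\to M'$ is a submersion that does not depend on $i$. Hence $L_{ij}\subset\ker D\rho$.

\medskip\noindent\textbf{Step (ii): $L_{ij}=\ker D\rho$ for all $i\neq j$.}
Let $\bx\in\Sigma$. The distribution $L_{ij}$ is involutive and contains $K_i$. Near $\bx$ it is therefore the pull-back under $\pr_i$ of an involutive distribution $\sL\subset\sF$ defined near $x_i$. This distribution is invariant.

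Suppose that $\sL$ has rank zero. Then $K_j\subset K_i$, and so $K_j=K_i$ because their ranks agree. Hence $\pr_j=f\circ\pr_i$ near $\bx$, for a local diffeomorphism $f$ with $\pi\circ f=\pi$. Every $\xi\in\sV$ is tangent to $\Sigma$, so $f$ preserves $\xi$. By (E2), $f$ extends to a symmetry. The identity $\pi\circ f=\pi$ extends to all of $M$ by the transitivity of $\G$. Thus $f\in Z$ and $x_j=f(x_i)$. But then $\bar p(x_i,x_j)=1$, which is impossible for $\bx\in\mathcal C$.

So $\sL$ has positive rank. By (E1) it extends to an invariant foliation, and the minimality of $\sF$ gives $\sL=\sF$ near $x_i$. This proves the claim.

\medskip
Now fix $\bx^0\in\Sigma$. Let $F$ be the fibre of $\pi$ containing its coordinates, and let $\Sigma'=\Sigma\cap F^n$, which is a level set of $\rho$. The maps $\pr_i:\Sigma'\to F$ are submersions with kernels $K_i$. By Step (ii),
\begin{equation}\label{eq:chow}
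K_i\text{ and }K_j\text{ are bracket generating on }\Sigma'\text{ whenever }i\ne j .
\end{equation}

\medskip\noindent\textbf{Step (iii): the random colouring of $F$.}
Let $O'\subset F$ be the set of points whose image in $\bar M$ has a collapsing neighbourhood. We call the $\approx$-classes in $O'$ \emph{colours}. They are open in $F$. Almost surely, the following three statements hold.
\begin{enumerate}[(a)]
\item $O'$ is dense in $F$.
\item There are at most $n$ colours.
\item The coordinates of every point of $\Sigma'\cap(O')^n$ have $n$ different colours.
\end{enumerate}
For (a) and (b), apply Lemmas \ref{lem:clusters}(i) and \ref{lem:factor} to a countable dense subset of $F$, which meets every colour. For (c), note that almost surely no point of a fixed countable dense subset of $\Sigma'$ has two $\approx$-related coordinates, and use that colours are open.

Fix a realisation for which (a)--(c) hold. Each $\pr_i$ is an open map, so $\Sigma'\cap(O')^n$ is dense in $\Sigma'$. Let $J$ be the set of points of $F$ all of whose neighbourhoods meet at least two colours. It is closed and disjoint from $O'$. Hence the sets
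\[
J_i=\pr_i^{-1}(J)\subset\Sigma'
\]
are closed and nowhere dense.

\medskip\noindent\textbf{Step (iv): no point lies in exactly one of the sets $J_i$.}
Suppose that $\bx\notin J_j$ for all $j\ne i$. Choose an open neighbourhood $\mathcal U$ of $\bx$ in $\Sigma'$ such that each $\pr_j(\mathcal U)$, $j\ne i$, meets only one colour. By (b) and (c), the $i$-th coordinate takes the single remaining colour on all of $\mathcal U\cap(O')^n$. The values of this coordinate are dense in the open set $\pr_i(\mathcal U)$, and colours are open. So $\pr_i(\mathcal U)$ meets no other colour, and $\bx\notin J_i$.

\medskip\noindent\textbf{Step (v): all the sets $J_i$ are empty.}
Suppose not. Choose $\bx\in\bigcup_iJ_i$ for which the index set $S(\bx)=\{i:\bx\in J_i\}$ has the smallest cardinality. By Step (iv), it contains two distinct indices $i,j$.

The sets $J_l$ are closed, so $S(\bx')\subset S(\bx)$ for all $\bx'$ in a neighbourhood $\mathcal U$ of $\bx$. By minimality, $S(\bx')$ is either empty or equal to $S(\bx)$. Therefore
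\[
J_i\cap\mathcal U=J_j\cap\mathcal U .
\]
A curve tangent to $K_i$ that starts in $J_i$ remains in $J_i$, and the same is true with $j$ in place of $i$. So a curve in $\mathcal U$ that starts at $\bx$ and is piecewise tangent to $K_i$ or $K_j$ remains in $J_i$. By \eqref{eq:chow} and the Chow--Rashevsky theorem, such curves fill a neighbourhood of $\bx$. This is impossible, because $J_i$ is nowhere dense.

\medskip\noindent\textbf{Step (vi): conclusion.}
Let $U\subset\pr_1(\Sigma')$ be a deterministic connected open neighbourhood of $x^0_1$ in $F$. By Step (v), almost surely $U\cap J=\emptyset$. Together with (a), this shows that each point of $U$ has a neighbourhood meeting exactly one colour. Since $U$ is connected, it meets exactly one colour. Each fixed point of $U$ lies in $O'$ almost surely, so
\[
\bar p(x^0_1,y)=1\qquad\text{for all }y\in U .
\]

Let $x\in F$ be arbitrary. By (F4), some control steers $x^0_1$ to $x$. It induces a diffeomorphism between neighbourhoods of these two points that preserves $\sF$. By Lemma \ref{lem:clusters}(iii), it maps pairs with $\bar p=1$ to pairs with $\bar p=1$. Hence $\bar p(x,\cdot)=1$ on a neighbourhood of $x$ in $F$.

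The relation $\bar p=1$ is an equivalence relation, and we have shown that its classes in $F$ are open. Since $F$ is connected, there is only one class. This contradicts $\bar p(x^0_1,x^0_2)=0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
By Lemmas \ref{lem:factor} and \ref{lem:foliation}, the factor $M'$ in Proposition \ref{prop:step} is a stable system on a simply connected manifold of smaller dimension. Induction on the dimension gives the tower and the formula. The groups $Z_i$ are finite and act freely by Lemma \ref{lem:sym}.

If weak synchronisation fails, then $N(M)\ge2$, so some $Z_i$ is non-trivial. Conversely, a factor with a non-trivial symmetry has at least two sinks by Lemma \ref{lem:sym}. Then so does $M$, by Lemma \ref{lem:factor}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
(i) Fix a prime $l$, and take homology with coefficients in $\mathbb F_l$. We show by induction that every $M_i$ is acyclic. Suppose that $M_{i-1}$ is acyclic. Let $a$ and $b$ be the largest degrees in which $M_i$ and $F_i$, respectively, have non-zero homology. They are finite because these spaces are manifolds. The base $M_i$ is simply connected, so the Serre spectral sequence of $\pi_i$ has
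\[
E^2_{a,b}=H_a(M_i)\otimes H_b(F_i)\ne0 .
\]
No non-zero differential enters or leaves this corner. Thus $H_{a+b}(M_{i-1})\ne0$, and so $a=b=0$.

The group $\mathbb Z/l$ cannot act freely on an $\mathbb F_l$-acyclic manifold. The quotient would be a manifold with the homology of the group $\mathbb Z/l$, which is non-zero in every degree. Hence no prime divides $|Z_i|$, and $N(M)=1$. Now apply Lemma \ref{lem:clusters}(v).

(ii) All the $F_i$ are closed manifolds, and $\chi(M)=\prod_i\chi(F_i)$. The group $Z_i$ acts freely on $F_i$, so $|Z_i|$ divides $\chi(F_i)$. This proves the first claim.

Now assume (H), and let the fundamental group have finite order $k$. Lift the equation to the universal cover $\widetilde M$, which is closed. The lifted equation satisfies (H), generates a flow and has an invariant probability measure. A connected subset of $\widetilde M$ has small diameter whenever its projection does. So the sheets above a small collapsing ball collapse, and the lift is a stable system. By Lemma \ref{lem:sym}, $N(\widetilde M)=kN(M)$. Since $\chi(\widetilde M)=k\chi(M)$, the claim follows from the simply connected case.
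\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Rd}]
By Lemma \ref{lem:lyap}, the equation is a stable system. Corollary \ref{cor:top}(i) gives weak synchronisation. In particular, $|\varphi_t(x)-\varphi_t(y)|\to0$ in probability. Together with mixing, this gives convergence to the diagonal coupling.

Fix $\gamma\in(0,-\ltop)$. The point $\varphi_n(x)$ is independent of the noise after time $n$, and its law converges to $\mu$ in total variation. So, with probability tending to $1$, the bound \eqref{eq:smt} holds at $(\theta_n\omega,\varphi_n(x))$ and
\[
|\varphi_n(x)-\varphi_n(y)|<\alpha(\theta_n\omega,\varphi_n(x)).
\]
On this event, the left-hand side of \eqref{eq:rate} is at most $-\gamma$. Hence it is at most $-\gamma$ almost surely, and we let $\gamma\uparrow-\ltop$.
\end{proof}

\begin{remark}
Simple connectivity enters the construction of the tower through Lemma \ref{lem:ext}. We do not know whether $N$ divides $\chi(M)$ for closed manifolds with infinite fundamental group. Nor do we know whether analyticity can be dropped from (H$'$).
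\end{remark}

\section{Applications to sampling}\label{sec:appl}

\subsection{Every elliptic sampler has a synchronising noise frame}

\begin{theorem}\label{thm:frames}
Let $L$ be the generator of an elliptic SDE in the standard setting that has an invariant probability measure $\mu$. For every $\Lambda>0$ there is an SDE in the standard setting, with the same generator $L$, which has $\ltop\le-\Lambda$ and synchronises weakly. On $\R^d$, the noise needs to be changed only inside a prescribed ball.
\end{theorem}

\begin{proof}
\textbf{Step (i): the frame.}
Fix a coordinate ball. Let $\zeta\not\equiv0$ be a smooth function with compact support in this ball, and put $E_i=\zeta\partial_i$. If $\zeta$ is small enough, then $L-\frac12\sum_iE_i^2$ is elliptic, and we can write
\[
L=V_0+\frac12\sum_kV_k^2+\frac12\sum_{i=1}^dE_i^2
\]
with finitely many smooth fields $V_k$, $k\geq1$, that span the tangent bundle. On $\R^d$, with $a=\sigma\sigma^T$, we take the columns of $\sigma(\mathrm{Id}-\zeta^2\sigma^Ta^{-2}\sigma)^{1/2}$. These agree with the columns of $\sigma$ outside the ball.

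On a closed manifold we make one further change, modelled on the overcomplete frame of \cite[Section 3.3]{GGH26}. Let $u=(u_l)_l$ be an embedding of $M$ into an open hemisphere of a unit sphere. Replace the family $(V_k)_{k\geq1}$ by $(u_lV_k)_{k,l}$. Since $\sum_lu_l^2=1$, this does not change $L$. For $x\ne y$ the vectors $u(x)$ and $u(y)$ are linearly independent. So the new fields span the tangent space of $M\times M$ off the diagonal.

Now, for a parameter $\kappa>0$, replace each $E_i$ by the two fields
\[
C_i=\cos(\kappa x_i)E_i,\qquad S_i=\sin(\kappa x_i)E_i .
\]
We have $C_i^2+S_i^2=E_i^2$, so the generator is still $L$.

\medskip\noindent\textbf{Step (ii): the exponent.}
Let a hat denote the lift of a vector field to $TM$, with coordinates $(x,v)$. Put $D_i=\zeta v_i\partial_{v_i}$. Then
\[
\widehat C_i=\cos(\kappa x_i)\widehat E_i-\kappa\sin(\kappa x_i)D_i,\qquad
\widehat S_i=\sin(\kappa x_i)\widehat E_i+\kappa\cos(\kappa x_i)D_i ,
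\]
and therefore $\widehat C_i^2+\widehat S_i^2=\widehat E_i^2+\kappa^2(D_i^2-\zeta D_i)$. So the generator of the tangent process is
\[
\widehat L_\kappa=\widehat L_0+\tfrac12\kappa^2\zeta^2Q,\qquad Q=\sum_iv_i^2\partial_{v_i}^2,
\]
where $\widehat L_0$ does not depend on $\kappa$.

For $v\neq0$, let $w_i=v_i^2+\varepsilon^2|v|^2$ and $h=\sum_iw_i^{1/4}$. We have $Qw_i=2w_i$ and $\sum_jv_j^2(\partial_{v_j}w_i)^2\ge4v_i^4$. Hence
\[
Qw_i^{1/4}\le w_i^{1/4}\Big(\frac12-\frac{3v_i^4}{4w_i^2}\Big).
\]
Let $|v|=1$. The right-hand side is at most $-\frac15|v_i|^{1/2}$ if $|v_i|\ge10\varepsilon$, and it is at most $2\sqrt\varepsilon$ otherwise. Some coordinate satisfies $|v_i|\ge d^{-1/2}$. So, for small $\varepsilon$, we get $Qh<0$ on the unit sphere. By homogeneity and the concavity of the logarithm, $\psi=2\log h$ satisfies $Q\psi\le-c$ for some $c>0$. Moreover $\psi(sv)=\psi(v)+\log s$ for $s>0$.

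Using a partition of unity, choose a smooth function $\Psi$ on $TM$ minus the zero section with the same homogeneity. We require that $\Psi=\psi$ above a neighbourhood of the support of $\zeta$, and that $\Psi=\log|v|$ outside the ball. Then $\Psi-\log|v|$ and $\widehat L_0\Psi$ are bounded, so
\[
\widehat L_\kappa\Psi\le C-\tfrac12c\kappa^2\zeta^2
\]
with $C$ independent of $\kappa$. Along the tangent process, the martingale part of $\Psi$ has quadratic variation $O(t)$. By It\^o's formula and the ergodic theorem,
\[
\ltop\le C-\tfrac12c\kappa^2\int\zeta^2\,\dd\mu .
\]
Since $\mu$ has full support, this is at most $-\Lambda$ for large $\kappa$.

\medskip\noindent\textbf{Step (iii): synchronisation.}
On $\R^d$, apply Theorem \ref{thm:Rd}. On a closed manifold, the equation is a stable system by Lemma \ref{lem:lyap}. By Step (i), $\G$ acts transitively on each component of the complement of the diagonal in $M\times M$, and each such component accumulates on the diagonal. The set $\{p=0\}$ is closed, $\G$-invariant and disjoint from the diagonal. So it is empty, and Lemma \ref{lem:clusters}(iv) gives $N=1$.
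\end{proof}

This also shows that free actions of finite groups do produce several sinks.

\begin{corollary}
Let a finite group $Z$ act smoothly and freely on a closed connected manifold $M$. Then there is an elliptic SDE on $M$ with $\ltop<0$ and $N=|Z|$. In particular, the possible values of $N$ for elliptic stable systems are $1$ and $2$ on $S^{2k}$, $k\geq1$, and all positive integers on $S^{2k+1}$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:frames} on $M/Z$ and lift the equation to $M$. The exponent is unchanged, and Lemma \ref{lem:sym} gives $N=|Z|$. For spheres, use the antipodal map, the action of the roots of unity on $S^{2k+1}\subset\mathbb C^{k+1}$, and Corollary \ref{cor:top}(ii).
\end{proof}

\subsection{McKean--Vlasov systems}

Consider
\[
\dd Y_t=b(Y_t,\mu_t)\,\dd t+\sigma(Y_t,\mu_t)\,\dd W_t,
\]
where $\mu_t\in\mathcal P_2(\R^d)$ solves the associated nonlinear Fokker--Planck equation. Assume, as in \cite[Section 4]{GGH26}, that the pair $(Y_t,\mu_t)$ generates a random dynamical system and that the following conditions hold.
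\begin{enumerate}[(M1)]
\item There are $\mu^\infty$ and $\lambda>0$ such that $\mathcal W_2(\mu_t,\mu^\infty)\le C_{\mu_0}\e^{-\lambda t}$ for every $\mu_0$.
\item The frozen SDE, with coefficients $b(\cdot,\mu^\infty)$ and $\sigma(\cdot,\mu^\infty)$, is strongly mixing with respect to $\mu^\infty$. Its semigroup acts on probability measures with a Lipschitz constant, for the bounded-Lipschitz metric, that is uniform in time.
\item We have $\sup_t\EE|Y_t|<\infty$ for all initial data, and
\[
|b(y,\mu)-b(y,\nu)|+|\sigma\sigma^T(y,\mu)-\sigma\sigma^T(y,\nu)|\le K\,(1+|y|)\,\mathcal W_2(\mu,\nu),
\]
where $K$ is a non-decreasing function of the second moments of $\mu$ and $\nu$.
\end{enumerate}
Under these conditions, \cite[Theorem 4.4, Proposition 4.5 and Theorem 4.9]{GGH26} state the following. If the statistical equilibrium of the frozen SDE is a Dirac mass, then the pair $(Y_t,\mu_t)$ synchronises weakly. Moreover, the joint law of two McKean--Vlasov solutions with common noise converges weakly to the diagonal coupling of $\mu^\infty$, from every initial law in $\mathcal P_2(\R^{2d})$. Theorem \ref{thm:Rd} supplies the hypothesis of this transfer principle.

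\begin{corollary}
Assume \textup{(M1)--(M3)}, and suppose that the frozen SDE satisfies the assumptions of Theorem \ref{thm:Rd}, including $\ltop<0$. Then the McKean--Vlasov system synchronises weakly, and its two-point law converges to the diagonal coupling of $\mu^\infty$.
\end{corollary}

\end{document}
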